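\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\spdim}{spdim}
\DeclareMathOperator{\pdim}{pdim}
\newcommand{\set}[1]{\{#1\}}
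\newcommand{\with}{\,:\,}

\begin{document}
\title[Projective dimension and Stanley projective dimension]{The Stanley projective dimension is not bounded by any function of the projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 05E40; Secondary: 13C15, 13F55.}
\keywords{Monomial ideal; Stanley depth; projective dimension; Cohen-Macaulay complex; interval partition.}

\begin{abstract}
Let $\KK$ be a field and $c$ a positive integer. We construct, for a suitable $n$, a Cohen-Macaulay squarefree monomial ideal $I$ of height three in $R=\KK[X_1,\ldots,X_n]$ such that
\[ \sdepth R/I = n-3 \quad\text{and}\quad \sdepth I \leq n-c. \]
We also construct a Cohen-Macaulay squarefree monomial ideal of height five with $\sdepth R/I\leq n-c$. Thus no function of the projective dimension bounds the Stanley projective dimension, either for ideals or for their quotient rings. Moreover, Herzog's conjecture $\sdepth I\geq\sdepth R/I$ fails by an arbitrarily large amount in height three. In the opposite direction, we show that quotient rings of Stanley projective dimension at most three can have arbitrarily large projective dimension.
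\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Stanley \cite{St} conjectured in 1982 that the depth of a multigraded module never exceeds a certain combinatorial invariant, now known as its \emph{Stanley depth}. Following Apel \cite{A1,A2}, the problem has been studied mainly for a monomial ideal $I$ in $R=\KK[X_1,\ldots,X_n]$ and for the ring $R/I$. A companion conjecture of Herzog \cite[Conjecture 64]{H} compares these two modules and predicts that $\sdepth I\geq\sdepth R/I$.
\medskip

The work of Ichim, Katth\"an and Moyano-Fern\'andez shows that the quantity which governs these problems is the \emph{Stanley projective dimension}
\[ \spdim M := n-\sdepth M. \]
For $M=I$ and $M=R/I$ it is unchanged by polarization \cite{IKM1}, and it depends only on the lcm-lattice of $I$ \cite{IKM2}. The projective dimension has the same two properties. In this language the three conjectures read
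\[ \spdim I\leq\pdim I,\qquad \spdim R/I\leq\pdim R/I,\qquad \spdim I\leq\spdim R/I. \]

All three hold for ideals with at most five generators \cite{IKM3}. The second holds for Cohen-Macaulay ideals of height two and Gorenstein ideals of height three \cite{HJY}, and the third for squarefree ideals in at most seven variables \cite{KY}. On the other hand, Duval, Goeckner, Klivans and Martin \cite{DGKM} disproved the second by constructing a Cohen-Macaulay simplicial complex which is not partitionable. Their example has $\pdim R/I=12$ and $\spdim R/I=13$. Katth\"an \cite{K} proposed a conjecture on Betti posets which would imply the first inequality and would limit the error in the second to one.

Behind all these statements lies the question whether the invariants control one another at all.

\begin{question}\label{q:main}
Is there a function $f:\NN\to\NN$ such that one of the following inequalities holds for all monomial ideals, in any number of variables?
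\begin{enumerate}
\item[(a)] $\spdim I\leq f(\pdim I)$;
\item[(b)] $\spdim R/I\leq f(\pdim R/I)$;
\item[(c)] $\spdim I\leq f(\spdim R/I)$.
\end{enumerate}
\end{question}

The main result of this paper (Corollary \ref{cor:main}) is that the answer is negative in all three cases, over every field. It follows from two constructions.

First, $\spdim I$ is unbounded on the Stanley-Reisner ideals of shellable complexes of codimension three (Theorem \ref{thm:ideal}). These ideals satisfy
\[ \pdim I=2 \quad\text{and}\quad \spdim R/I=\pdim R/I=3, \]
so they settle (a) and (c) at once. The value $\pdim I=2$ is the least possible, because Stanley's inequality holds when $\pdim I\leq1$.

Second, $\spdim R/I$ is unbounded on the Cohen-Macaulay complexes of codimension five (Theorem \ref{thm:quotient}). This settles (b). It also shows that, in this fixed codimension, a Cohen-Macaulay complex and any prescribed number of its highest skeleta can all fail to be partitionable.
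\medskip

Both theorems come from one operation on simplicial complexes, which is performed on the Alexander dual side. We place a copy of a given complex at each node of a graph without short cycles. Along each edge, one facet of either copy is joined to the whole of the other copy. This operation preserves the bound $\pdim I\leq 2$, whereas for a suitable graph it raises $\spdim I$. It can therefore be repeated indefinitely. The general strategy of gluing many copies of a complex and applying the pigeonhole principle is taken from \cite{DGKM}, where all copies are glued along one common subcomplex.
\medskip

The paper has the following structure. Section \ref{section:pre} translates the problem into one about partitions of set families into intervals. Section \ref{section:graphs} introduces the operation and establishes its two properties, Proposition \ref{prop:filtered} and Lemma \ref{lem:clash}. The main results are proved in Section \ref{section:main}.

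Section \ref{section:further} completes the comparison. The projective dimension is not bounded by a function of the Stanley projective dimension either (Proposition \ref{prop:reverse}). However, all three conjectures become true up to a factor which is logarithmic in the number of generators (Proposition \ref{prop:log}).
\medskip

For background on Stanley-Reisner rings and monomial ideals we refer to the books \cite{BH} and \cite{MS}.

\section{Prerequisites}\label{section:pre}

Let $\KK$ be a field, $V$ a set with $n$ elements and $R=\KK[X_v\with v\in V]$, with its $\ZZ^n$-grading. A \emph{Stanley decomposition} of a finitely generated graded $R$-module $M$ is a finite decomposition
\[ M=\bigoplus_i m_i\KK[Y_i] \]
as a graded vector space. Here $m_i$ is homogeneous, $Y_i$ is a set of variables, and $m_i\KK[Y_i]$ is free over $\KK[Y_i]$. The Stanley depth $\sdepth M$ is the maximum of $\min_i|Y_i|$ over all such decompositions. It is at most $\dim M$.
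\medskip

A \emph{complex} on $V$ is a nonempty family $\Delta\subseteq2^V$ which is closed under taking subsets. We do not require every singleton to be a face. The family of nonfaces is denoted by $\cN(\Delta):=2^V\setminus\Delta$. For $\sigma\subseteq V$ set $u_\sigma:=\prod_{v\notin\sigma}X_v$, and let
\[ I(\Delta):=(u_\sigma\with\sigma\in\Delta)\subseteq R. \]
Then $u_\sigma\in I(\Delta)$ if and only if $\sigma\in\Delta$. Every nonzero squarefree monomial ideal has this form. The minimal generators of $I(\Delta)$ correspond to the facets of $\Delta$, and its minimal primes are the ideals $(X_v\with v\in\sigma)$ for the minimal nonfaces $\sigma$. Note that $I(\Delta)$ is the Stanley-Reisner ideal of the Alexander dual $\Delta^\vee=\set{V\setminus\sigma\with\sigma\in\cN(\Delta)}$.

For $A\subseteq B\subseteq V$, the \emph{interval} $[A,B]$ consists of the sets $\sigma$ with $A\subseteq\sigma\subseteq B$. We call $A$ its \emph{bottom}. By a \emph{partition} of a family $\cS\subseteq2^V$ we always mean a partition into intervals. Its \emph{width} is the largest cardinality of a bottom, and $w(\cS)$ denotes the least width of a partition of $\cS$.

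The next statement is the squarefree case of \cite[Theorems 2.1 and 2.4]{HVZ}, with every set replaced by its complement. This dual point of view goes back to Soleyman Jahan \cite{SJ}.

\begin{theorem}[Herzog, Vladoiu, Zheng]\label{thm:HVZ}
If $\Delta\neq2^V$ is a complex on $V$, then
\[ \spdim I(\Delta)=w(\Delta)\quad\text{and}\quad\spdim R/I(\Delta)=w(\cN(\Delta)). \]
\end{theorem}

Lower bounds for the width will be obtained by restricting partitions.

\begin{lemma}\label{lem:restrict}
Let $\cP$ be a partition of $\cS\subseteq2^V$, and let $Y,Z\subseteq V$ be disjoint. Then the family $\set{\tau\subseteq Y\with\tau\cup Z\in\cS}$ is partitioned by the intervals $[A\cap Y,B\cap Y]$, where $[A,B]$ runs over the members of $\cP$ with $A\subseteq Y\cup Z$ and $Z\subseteq B$.
\end{lemma}
\begin{proof}
For $\tau\subseteq Y$ we have $\tau\cup Z\in[A,B]$ if and only if $A\subseteq Y\cup Z$, $Z\subseteq B$ and $A\cap Y\subseteq\tau\subseteq B\cap Y$.
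\end{proof}

Upper bounds for the projective dimension will come from prime filtrations, as in \cite[Section 1]{HVZ}.

\begin{definition}
A \emph{filtration} of $\cN(\Delta)$ is a partition
\[ [A_1,B_1],\ldots,[A_r,B_r] \]
of $\cN(\Delta)$, ordered so that for every $t$ the union of the first $t$ intervals is closed under taking supersets. We say that $\Delta$ is \emph{$k$-filtered} if $\cN(\Delta)$ has a filtration of width at most $k$.
\end{definition}

\begin{lemma}\label{lem:pdim}
If $\Delta\neq 2^V$ is $k$-filtered, then $\pdim R/I(\Delta)\leq k$.
\end{lemma}
\begin{proof}
Removing the first $t$ intervals from $2^V$ leaves a complex $\Delta_t$. The ideals $I_t:=I(\Delta_t)$ form a chain from $I_0=R$ down to $I_r=I(\Delta)$, and $I_{t-1}/I_t$ is generated by $u_{B_t}$. A monomial with support $\tau$ multiplies $u_{B_t}$ into $I_t$ if and only if $B_t\setminus\tau\in\Delta_t$, that is, if and only if $\tau$ meets $A_t$. Up to a shift of degrees, we obtain
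\[ I_{t-1}/I_t\cong R/(X_v\with v\in A_t). \]
This module has projective dimension $|A_t|\leq k$, and the claim follows.
\end{proof}

We often produce intervals in the following way. Fix a total order on $V$. A condition of the form $\min(\sigma\cap Y)=x$ says that $\sigma$ contains $x$ and avoids the smaller elements of $Y$. Hence a nonempty family of sets $\sigma$ which is defined by $k$ such conditions is an interval whose bottom has at most $k$ elements.

\section{Complexes over labeled graphs}\label{section:graphs}

Throughout this section $\Delta$ is a complex on $V$ and $\cF$ is its set of facets. A \emph{labeled graph} is a finite simple graph $G$ on a nonempty set $\Omega$ of nodes, together with a label $F_{ij}=F_{ji}\in\cF$ for each edge $ij$. For $\sigma\subseteq V$ and $i\in\Omega$ we write $\sigma^{(i)}:=\sigma\times\set{i}$. We abbreviate $V^{(i)}$ to $V_i$, and we denote the copy of $\Delta$ on $V_i$ by $\Delta_i$.

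\begin{definition}\label{def:main}
For each node $i$ of a labeled graph $G$, set
\[ Z_i:=\bigcup_{j\text{ adjacent to }i}F_{ij}^{(j)}\qquad\text{and}\qquad W_i:=V_i\cup Z_i. \]
The complex $\Delta^G$ on $V\times\Omega$ consists of the sets $\sigma$ for which there is a node $i$ with $\sigma\subseteq W_i$ and $\sigma\cap V_i\in\Delta_i$.
\end{definition}

In other words, $\Delta^G$ is the union over all $i$ of the join of $\Delta_i$ with the full simplex on $Z_i$. Note that $Z_i$ is disjoint from $V_i$.

\begin{lemma}\label{lem:induced}
Let $\sigma\subseteq W_i$. Then $\sigma\in\Delta^G$ if and only if $\sigma\cap V_i\in\Delta_i$. If $\sigma\notin\Delta^G$, then $\sigma$ is contained in no $W_j$ with $j\neq i$.
\end{lemma}
\begin{proof}
Suppose that $\sigma\subseteq W_j$ for some $j\neq i$. Then $\sigma\cap V_i\subseteq Z_j\cap V_i$, and the latter set is either $F_{ij}^{(i)}$ or empty. Thus $\sigma\cap V_i\in\Delta_i$ and $\sigma\in\Delta^G$. If there is no such $j$, then both assertions are immediate from the definition.
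\end{proof}

The first property of the construction is that it keeps the projective dimension bounded. Recall that a graph has \emph{girth at least five} if it has no cycle of length three or four.

\begin{proposition}\label{prop:filtered}
If $\Delta$ is $3$-filtered and $G$ has girth at least five, then $\Delta^G$ is $3$-filtered.
\end{proposition}
\begin{proof}
Let $\cU$ be the family of all subsets of $V\times\Omega$ which are contained in no $W_i$. It consists of nonfaces and is closed under taking supersets. We begin by filtering $\cU$.

Fix a total order on $V\times\Omega$ and let $\sigma\in\cU$. Set $x:=\min\sigma$, and let $i$ be the node with $x\in V_i$. Set $y:=\min(\sigma\setminus W_i)$, and let $l\neq i$ be the node with $y\in V_l$. We claim that there is at most one node $j$ with $x,y\in W_j$. Such a node differs from $i$, since $y\notin W_i$. So $j$ is adjacent to $i$, and it is either equal or adjacent to $l$. Two such nodes would give a triangle if one of them were $l$, and a cycle of length four otherwise. This proves the claim.

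If the node $j$ exists, set $z:=\min(\sigma\setminus W_j)$. Otherwise set $z:=y$. Define $\kappa(\sigma):=(x,y,z)$. By the claim, every set containing $x$, $y$ and $z$ belongs to $\cU$. So a nonempty fiber of $\kappa$ is described by the conditions on minima alone, and it is an interval with bottom $\set{x,y,z}$. Moreover, if $\sigma\subseteq\sigma'$, then $\kappa(\sigma')\leq\kappa(\sigma)$ in the lexicographic order. We list the fibers by increasing value of $\kappa$. Every initial union of this list is then closed under taking supersets.

By Lemma \ref{lem:induced}, each of the remaining nonfaces lies in exactly one $W_i$, and the nonfaces in $W_i$ are the sets $\sigma\subseteq W_i$ with $\sigma\cap V_i\notin\Delta_i$. Let $[A_1,B_1],\ldots,[A_r,B_r]$ be a filtration of $\cN(\Delta)$ of width at most $3$. For one node $i$ after the other, append to our list the intervals
\[ [A_1^{(i)},\,B_1^{(i)}\cup Z_i],\ \ldots,\ [A_r^{(i)},\,B_r^{(i)}\cup Z_i]. \]
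The result is a partition of $\cN(\Delta^G)$ of width at most $3$.

It remains to check the order. Let $\sigma$ lie in the $t$-th interval for the node $i$, and let $\sigma'\supseteq\sigma$. If $\sigma'\subseteq W_i$, then $\sigma'$ lies in one of the first $t$ intervals for this node. If not, then $\sigma'\in\cU$, because $\sigma$ is contained in no other $W_j$. Hence the list is a filtration.
\end{proof}

For the second property we need graphs in which every label is spread over all large sets of nodes.

\begin{lemma}\label{lem:graph}
For every integer $q\geq1$ there is a labeled graph of girth at least five with the following property: for every $F\in\cF$, every set of at least $|\Omega|/q$ nodes contains both ends of an edge with label $F$.
\end{lemma}
\begin{proof}
Let $m:=|\cF|$, and choose $\varepsilon>0$ so small that
\[ \frac1{2q}\Bigl(\frac1{q\varepsilon}-1\Bigr)\geq m(m+1). \]
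By a theorem of Erd\H{o}s \cite{E}, there is a graph of girth at least five, say on $N$ nodes, in which every independent set has at most $\varepsilon N$ nodes. By Tur\'an's theorem, a graph with $s$ nodes and $e$ edges has an independent set of size at least $s^2/(2e+s)$. Therefore any set of $s\geq N/q$ nodes spans at least
\[ \frac s2\Bigl(\frac s{\varepsilon N}-1\Bigr)\geq m(m+1)N \]
edges. Now choose the labels independently and uniformly at random. The probability that some label is missing from some such set is at most
\[ 2^N\,m\,(1-1/m)^{m(m+1)N}\leq 2^N\,m\,\exp(-(m+1)N)<1. \qedhere\]
\end{proof}

The obstruction which we exploit is elementary: two intervals $[A,B]$ and $[A',B']$ meet as soon as $A\subseteq B'$ and $A'\subseteq B$. An analogous condition is called a \emph{clash} in learning theory \cite{KSZ}. The auxiliary set $T$ in the next lemma will be empty when we treat ideals, but it is needed for quotient rings.

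\begin{lemma}\label{lem:clash}
Let $T$ be a finite set, and let $G$ be as in Lemma \ref{lem:graph} with $q=2^{|T|}\,|\cF|$. Let $\cP$ be a family of pairwise disjoint intervals of subsets of the disjoint union $T\sqcup(V\times\Omega)$. Then it is impossible that for every node $i$ there is an interval $[A_i,B_i]\in\cP$ with
\begin{equation}\label{eq:star}
A_i\setminus T\in\Delta_i,\qquad A_i\setminus T\neq\emptyset,\qquad Z_i\subseteq B_i.\tag{$\star$}
\end{equation}
\end{lemma}
\begin{proof}
Suppose that such intervals exist. For each $i$ choose a facet $F_i\in\cF$ with $A_i\setminus T\subseteq F_i^{(i)}$. The pair $(A_i\cap T,F_i)$ takes at most $q$ values, so it takes one value $(C,F)$ on at least $|\Omega|/q$ nodes. Two of these nodes, say $i$ and $j$, are joined by an edge with label $F$. Then
\[ A_j\subseteq C\cup F^{(j)}\subseteq A_i\cup Z_i\subseteq B_i, \]
and likewise $A_i\subseteq B_j$. Thus $A_i\cup A_j$ lies in both $[A_i,B_i]$ and $[A_j,B_j]$. These intervals are different, since $A_i$ meets $V_i$ and $A_j$ does not. This contradicts the assumption on $\cP$.
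\end{proof}

\section{Application to the conjectures of Stanley and Herzog}\label{section:main}

Both of our inductions start from the complex consisting of two points,
\[ \Sigma:=\set{\emptyset,\set1,\set2}\quad\text{on the set }\set{1,2}. \]
It has a single nonface, so it is $3$-filtered. It is not an interval, so $w(\Sigma)\geq1$.

\begin{proposition}\label{prop:width}
For every $c\geq1$ there is a $3$-filtered complex $\Delta$ with $w(\Delta)\geq c$.
\end{proposition}
\begin{proof}
For $c=1$ take $\Sigma$. Let $\Delta$ be $3$-filtered with $w(\Delta)\geq c$, and choose $G$ as in Lemma \ref{lem:clash} with $T=\emptyset$. Then $\Delta^G$ is $3$-filtered by Proposition \ref{prop:filtered}. We show that $w(\Delta^G)\geq c+1$.

Assume that $\Delta^G$ has a partition $\cP$ of width at most $c$, and fix a node $i$. By Lemma \ref{lem:induced},
\[ \set{\tau\subseteq V_i\with\tau\cup Z_i\in\Delta^G}=\Delta_i. \]
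So Lemma \ref{lem:restrict}, applied with $Y=V_i$ and $Z=Z_i$, yields a partition of $\Delta_i$. Its width is at least $c$. Hence there is an interval $[A_i,B_i]\in\cP$ with
\[ Z_i\subseteq B_i,\qquad A_i\cap V_i\in\Delta_i,\qquad |A_i\cap V_i|\geq c. \]
Since $|A_i|\leq c$, we have $A_i\subseteq V_i$. Thus \eqref{eq:star} holds for every node $i$, contrary to Lemma \ref{lem:clash}.
\end{proof}

\begin{theorem}\label{thm:ideal}
For every $c\geq1$ there are an integer $n$ and a pure shellable complex whose Stanley-Reisner ideal $I\subset R=\KK[X_1,\ldots,X_n]$ has height three and satisfies, over every field $\KK$,
\[ \sdepth R/I=\depth R/I=n-3,\qquad\depth I=n-2,\qquad\sdepth I\leq n-c. \]
\end{theorem}
\begin{proof}
Let $\Delta$ be a complex on $V$ as in Proposition \ref{prop:width}. Since $w(\Delta)\geq1$, we have $\Delta\neq2^V$. Let $Z$ be a set of three new elements, and put $V':=V\cup Z$ and $n:=|V'|$. Define
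\[ \Delta':=\set{\sigma\subseteq V'\with\sigma\cap V\in\Delta\ \text{ or }\ |\sigma|\leq2},\qquad I:=I(\Delta'). \]
For $\tau\subseteq V$ we have $\tau\cup Z\in\Delta'$ if and only if $\tau\in\Delta$. Lemma \ref{lem:restrict} gives $w(\Delta')\geq w(\Delta)\geq c$, so $\sdepth I\leq n-c$ by Theorem \ref{thm:HVZ}.

Take a filtration $[A_1,B_1],\ldots,[A_r,B_r]$ of $\cN(\Delta)$ of width at most $3$. Then $\cN(\Delta')$ is the disjoint union of the families
\[ \set{\sigma\in[A_t,B_t\cup Z]\with|\sigma|\geq3},\qquad t=1,\ldots,r. \]
Order $V'$ totally, and subdivide the $t$-th family according to the increasing sequence formed by the $3-|A_t|$ smallest elements of $\sigma\setminus A_t$. Each part is an interval whose bottom has exactly three elements. List the parts by increasing $t$, and for fixed $t$ by the lexicographic order of the sequences. Enlarging $\sigma$ never moves it to a later part, so this list is a filtration of $\cN(\Delta')$.

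By passing to complements we obtain an ordered partition of $(\Delta')^\vee$. Its initial unions are subcomplexes, and the largest set of each interval has $n-3$ elements. This is a shelling of $(\Delta')^\vee$. Hence $R/I$ is Cohen-Macaulay of dimension $n-3$, and $\depth I=n-2$. Finally, Theorem \ref{thm:HVZ} gives $\sdepth R/I\geq n-3$, and equality holds because $\dim R/I=n-3$.
\end{proof}

\begin{remark}\label{rem:sharp}
The ideals of Theorem \ref{thm:ideal} have $\pdim I=2$, and this value cannot be lowered. Indeed, let $0\to L_1\to L_0\to I\to0$ be a minimal graded free resolution. A nonzero term of a nonzero maximal minor matches each basis element of $L_1$, say of degree $b$, with a separate basis element of $L_0$ of some degree $a\leq b$. So the multigraded Hilbert series of $I$ is a sum of Hilbert series of modules $X^aR$ and $X^aR/X^bR$. The monomials of these modules therefore partition the monomials of $I$. Each of the modules has Stanley depth at least $n-1$, whence $\spdim I\leq1$. This is an instance of the comparison of Hilbert depth and Stanley depth in \cite{BKU}.
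\end{remark}

We now turn to quotient rings. A $3$-filtered complex $\Delta$ has $w(\cN(\Delta))\leq3$, so one such complex is of no use here. We use the join
\[ \Delta*\Gamma:=\set{\sigma\cup\tau\with\sigma\in\Delta,\ \tau\in\Gamma} \]
of two of them, and we apply Definition \ref{def:main} to each factor in turn.

\begin{proposition}\label{prop:join}
For all $a,b\geq1$ there are $3$-filtered complexes $\Delta$ and $\Gamma$, on disjoint sets $V$ and $T$, such that every partition of $\cN(\Delta*\Gamma)$ contains an interval $[A,B]$ with one of the following properties:
\begin{enumerate}
\item[(i)] $A\cap V\in\Delta$ and $|A\cap V|\geq a$;
\item[(ii)] $A\cap T\in\Gamma$ and $|A\cap T|\geq b$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $a=b=1$ let $\Delta$ and $\Gamma$ be copies of $\Sigma$. The nonfaces of the join are the sets which contain $V$ or $T$. Consider a partition in which no interval satisfies (i) or (ii). For $t\in T$, the interval containing $V\cup\set t$ has bottom $V$ or $V\cup\set t$, and the second possibility would satisfy (ii). So the interval containing $V$ contains $V\cup\set t$ for both elements $t$ of $T$, and it equals $[V,V\cup T]$. By symmetry, $[T,V\cup T]$ also belongs to the partition. These two intervals meet, a contradiction.

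By symmetry it now suffices to pass from $(a,b)$ to $(a+1,b)$. Let $\Delta$ and $\Gamma$ be suitable for $(a,b)$, and choose $G$ for $\Delta$ and $T$ as in Lemma \ref{lem:clash}. The complex $\Delta^G$ is $3$-filtered by Proposition \ref{prop:filtered}. We claim that $\Delta^G$ and $\Gamma$ are suitable for $(a+1,b)$.

If not, there is a partition $\cP$ of $\cN(\Delta^G*\Gamma)$ all of whose bottoms $A$ satisfy
\begin{align}
A\setminus T\in\Delta^G&\ \Longrightarrow\ |A\setminus T|\leq a,\label{eq:first}\\
A\cap T\in\Gamma&\ \Longrightarrow\ |A\cap T|<b.\label{eq:second}
\end{align}
Fix a node $i$. By Lemma \ref{lem:induced},
\[ \set{\tau\subseteq V_i\cup T\with\tau\cup Z_i\in\cN(\Delta^G*\Gamma)}=\cN(\Delta_i*\Gamma). \]
Apply Lemma \ref{lem:restrict} with $Y=V_i\cup T$ and $Z=Z_i$. The resulting partition of $\cN(\Delta_i*\Gamma)$ has an interval of type (i) or (ii), and type (ii) is excluded by \eqref{eq:second}. Hence there is an interval $[A_i,B_i]\in\cP$ with
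\[ A_i\setminus T\subseteq W_i,\qquad Z_i\subseteq B_i,\qquad A_i\cap V_i\in\Delta_i,\qquad|A_i\cap V_i|\geq a. \]
In particular $A_i\setminus T\in\Delta^G$, so \eqref{eq:first} forces $A_i\setminus T=A_i\cap V_i$. Thus \eqref{eq:star} holds for every node $i$, contrary to Lemma \ref{lem:clash}.
\end{proof}

\begin{theorem}\label{thm:quotient}
For every $c\geq1$ there are an integer $n$ and a squarefree monomial ideal $I\subset R=\KK[X_1,\ldots,X_n]$ such that, over every field $\KK$,
\[ \depth R/I=\dim R/I=n-5\qquad\text{and}\qquad\sdepth R/I\leq n-c. \]
\end{theorem}
\begin{proof}
We may assume that $c\geq6$. Take $\Delta$ and $\Gamma$ from Proposition \ref{prop:join} with $a=b=c$, and let $J:=I(\Delta*\Gamma)$ and $n:=|V|+|T|$. Then $w(\cN(\Delta*\Gamma))\geq c$, so $\sdepth R/J\leq n-c$ by Theorem \ref{thm:HVZ}.

The ideal $J$ is the product of $I(\Delta)$ and $I(\Gamma)$, which involve disjoint sets of variables. Thus $J\cong I(\Delta)\otimes_\KK I(\Gamma)$. By Lemma \ref{lem:pdim}, each factor has a free resolution of length at most $2$. The tensor product of these resolutions shows that $\pdim J\leq4$, that is, $\depth R/J\geq n-5$.

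Let $\Lambda$ be the complex with Stanley-Reisner ideal $J$. Let $\Lambda'$ consist of its faces with at most $n-5$ elements, and let $I$ be the Stanley-Reisner ideal of $\Lambda'$. We use the following theorem of Smith \cite{Sm}, see also \cite[Exercise 5.1.23]{BH}: if a Stanley-Reisner ring has depth at least $s$, then the faces with at most $s$ elements form a Cohen-Macaulay complex of dimension $s-1$. It shows that $R/I$ is Cohen-Macaulay of dimension $n-5$.

Every partition of $\Lambda'$ extends to a partition of $\Lambda$ by adding the intervals $[\sigma,\sigma]$ for the faces with $|\sigma|>n-5$. By Theorem \ref{thm:HVZ}, this gives $\sdepth R/I\leq\sdepth R/J\leq n-c$.
\end{proof}

Theorems \ref{thm:ideal} and \ref{thm:quotient} together yield the result announced in the introduction.

\begin{corollary}\label{cor:main}
Over every field, all three parts of Question \ref{q:main} have a negative answer, even for Cohen-Macaulay squarefree monomial ideals. Moreover, each of the differences
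\[ \depth I-\sdepth I,\qquad\sdepth R/I-\sdepth I,\qquad\depth R/I-\sdepth R/I \]
is unbounded on such ideals, the first two in height three and the last in height five. In particular, \cite[Conjecture 64]{H} is false.
\end{corollary}

Recall that a pure complex is \emph{partitionable} if it has a partition in which the largest set of every interval is a facet.

\begin{corollary}
For every $k\geq0$ there is a Cohen-Macaulay complex of some dimension $d-1\geq k$, with at most $d+5$ vertices, such that none of its skeleta of dimension $d-1,d-2,\ldots,d-1-k$ is partitionable.
\end{corollary}
\begin{proof}
Take the complex of Theorem \ref{thm:quotient} with $c=k+6$, and set $d=n-5$. Suppose that its skeleton of dimension $s-1$ is partitionable. Adding the larger faces as intervals of one element, we get $s\leq\sdepth R/I\leq d-k-1$.
\end{proof}

\begin{remark}
We do not know whether $\spdim R/I$ is bounded on the monomial ideals with $\pdim R/I=3$, or on those with $\pdim R/I=4$.
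\end{remark}

\section{Further comparisons of the two dimensions}\label{section:further}

The ideals constructed above have very many generators. The next result shows that this is unavoidable. Its proof is a greedy argument of a kind familiar from communication complexity, compare \cite{LS,KLMY}.

\begin{proposition}\label{prop:log}
Let $0\neq I\subsetneq R$ be a monomial ideal with $m$ minimal generators, and let $p:=\min\set{\pdim R/I,\ \spdim R/I}$. Then
\[ \spdim I\leq p\ln m\qquad\text{and}\qquad\max\set{\pdim R/I,\ \spdim R/I}\leq p\ln m+1. \]
\end{proposition}
\begin{proof}
Polarization preserves $m$ and the projective dimension. By \cite[Corollary 4.4]{IKM1} it also preserves $\spdim I$ and $\spdim R/I$. So we may assume that $I=I(\Delta)$ for a complex $\Delta$ with $m$ facets. A minimal nonface $\sigma$ gives a minimal prime of height $|\sigma|$, and it is a bottom in every partition of $\cN(\Delta)$. Hence $|\sigma|\leq p$.

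By Theorem \ref{thm:HVZ} and Lemma \ref{lem:pdim}, it suffices to prove the following. If $\Delta$ is any complex with $m$ facets whose minimal nonfaces have at most $p$ elements, then $w(\Delta)\leq p\ln m$, and $\cN(\Delta)$ has a filtration of width at most $p\ln m+1$. We use induction on $|V|$.

If $\Delta$ has a single facet $F$, then $\Delta=[\emptyset,F]$, and we sort the nonfaces by their least element outside $F$. Otherwise the union of the facets contains a minimal nonface $\sigma$. Every facet misses an element of $\sigma$, so some $v\in\sigma$ lies in at least one and at most $(1-1/p)m$ facets.

Consider the link and the deletion of $v$ as complexes on $V\setminus\set v$. They have at most $(1-1/p)m$ and at most $m$ facets, respectively, and their minimal nonfaces have at most $p$ elements. Apply the induction hypothesis to both. Add $v$ to all sets in the intervals for the link, and list these intervals before the ones for the deletion. This gives a partition of $\Delta$ and a filtration of $\cN(\Delta)$. They have the required widths, because $1+p\ln(1-1/p)\leq0$.
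\end{proof}

Finally we show that the logarithmic factor cannot be dropped from the bound on $\pdim R/I$ either. For a finite set $V$ and a set of points $\sigma\subseteq\set{0,1}^V$, let $D(\sigma)\subseteq V$ be the set of coordinates which take both values on $\sigma$. We call $\sigma$ \emph{spanning} if $D(\sigma)=V$.

\begin{lemma}\label{lem:cube}
For $1\leq k\leq3$, the spanning subsets of $\set{0,1}^k$ have a partition of width at most $3$.
\end{lemma}
\begin{proof}
For $k\leq2$, sort the spanning sets by their least point $x$ and, for each coordinate, by their least point which differs from $x$ in that coordinate.

For $k=3$, let $a_0,\ldots,a_3$ be the points with even coordinate sum, and let $b_i$ be the point opposite to $a_i$. A set is spanning if and only if it contains a pair $\set{a_i,b_i}$, or three of the $a_i$, or three of the $b_i$. Write $(A\mid E)$ for the interval of all sets which contain $A$ and avoid $E$. Take the interval $(a_0b_0\mid\emptyset)$, the seven intervals
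\begin{gather*}
(a_0a_1a_2\mid b_0),\qquad(a_0a_1a_3\mid b_0a_2),\qquad(a_0a_2a_3\mid b_0a_1),\\
(a_0a_1b_1\mid b_0a_2a_3),\qquad(a_0a_2b_2\mid b_0a_1a_3),\qquad(a_0a_3b_3\mid b_0a_1a_2),\\
(b_1b_2b_3\mid b_0a_1a_2a_3),
\end{gather*}
and the seven intervals obtained from these by exchanging the letters $a$ and $b$. They partition the family formed by the spanning sets which meet $\set{a_0,b_0}$ together with $\set{a_1,a_2,a_3}$ and $\set{b_1,b_2,b_3}$.

The remaining spanning sets are those which avoid $a_0,b_0$ and contain a pair. The ones containing the pair with index $1$ or $2$ are partitioned by
\[ (a_1b_1\mid a_0b_0),\qquad(a_2b_2\mid a_0b_0b_1),\qquad(a_2b_2b_1\mid a_0b_0a_1). \]
The others are the sets $\set{a_3,b_3}\cup\tau$, where $\tau$ is a face of the cycle $a_1,a_2,b_1,b_2$. We leave $\tau=\emptyset$ alone and match each vertex of this cycle with the edge which follows it.
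\end{proof}

The construction in the next proof replaces each cube of a cubical complex by a simplex. It is an abelian variant of a construction of Osajda \cite{O}, which Constantinescu, Kahle and Varbaro \cite{CKV} used to produce ideals of large regularity.

\begin{proposition}\label{prop:reverse}
For every $c$ there is a squarefree monomial ideal $I$ such that, over every field, $\spdim R/I\leq3$ and $\pdim R/I\geq c$.
\end{proposition}
\begin{proof}
For a complex $\Delta$ on $V$, let $\Delta^\square$ be the complex on $\set{0,1}^V$ whose faces are the sets $\sigma$ with $D(\sigma)\in\Delta$.

We first show that $w(\cN(\Delta))\leq3$ implies $w(\cN(\Delta^\square))\leq3$. It is enough to partition the sets $\sigma$ with $D(\sigma)\in[A,B]$, where $1\leq|A|\leq3$. Such a set lies in a unique subcube $Q$ obtained by fixing the coordinates outside $B$. Let $\pi:Q\to\set{0,1}^A$ be the projection. A set $\sigma\subseteq Q$ satisfies $D(\sigma)\in[A,B]$ if and only if $\pi(\sigma)$ is spanning. For each interval $[C,E]$ from Lemma \ref{lem:cube}, sort the sets $\sigma\subseteq Q$ with $\pi(\sigma)\in[C,E]$ by their least points in the fibers of $\pi$ over $C$. The classes are intervals whose bottoms have $|C|\leq3$ elements.

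Next we show that $\tilde H_i(\Delta;\KK)\neq0$ implies $\tilde H_{i+1}(\Delta^\square;\KK)\neq0$ for $i\geq0$. Let $\mathcal C$ be the union of those faces of the cube $[0,1]^V$ whose sets of directions belong to $\Delta$. Cover $\mathcal C$ by its maximal cubes and $\Delta^\square$ by the simplices on their vertex sets. The two covers have the same nerve, and all nonempty intersections are contractible. So $\mathcal C$ and $\Delta^\square$ are homotopy equivalent.

The cellular chain complex of $[0,1]$ has a basis consisting of the edge $e$, its boundary $\partial e$ and the vertex $o=0$. The chain complex of $\mathcal C$ is spanned by the tensor words in $e,\partial e,o$ in which the positions of $e$ form a face of $\Delta$. The words without $o$ span a direct summand. This summand is the augmented chain complex of $\Delta$, shifted up by one degree, which proves the assertion.

Now apply the operation $c$ times to $\Sigma$. We obtain a complex $\Delta$ with $w(\cN(\Delta))\leq3$ and $\tilde H_c(\Delta;\KK)\neq0$. By Hochster's formula \cite[Theorem 1.34]{MS}, the dimension of this homology group is the Betti number $\beta_{c+1,(1,\ldots,1)}(I(\Delta))$. Hence $I=I(\Delta)$ has $\pdim R/I\geq c$, while $\spdim R/I\leq3$ by Theorem \ref{thm:HVZ}.
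\end{proof}

\end{document}
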